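\documentclass[12pt]{amsart}
\usepackage{amssymb}

\title{Positivity of conformal blocks in arbitrary genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\nc}{\newcommand}
\nc{\mc}{\mathcal}
\nc{\mr}{\mathrm}
\nc{\mg}{\mathfrak}
\nc{\Q}{\mathbb{Q}}
\nc{\Z}{\mathbb{Z}}
\nc{\C}{\mathbb{C}}
\nc{\V}{\mathbb{V}}
\nc{\W}{\mathbb{W}}
\nc{\ov}{\overline}
\nc{\wt}{\widetilde}
\nc{\wh}{\widehat}
\nc{\la}{\lambda}
\nc{\ovl}{\ov{\lambda}}
\nc{\ovm}{\ov{\mu}}
\nc{\omc}{\ov{\mr{M}}}
\nc{\mgnb}{\omc_{g,n}}
\nc{\mgn}{\mr{M}_{g,n}}
\nc{\mnb}{\omc_{0,n}}
\nc{\hod}{\mr{L}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
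  We prove that for every simple Lie algebra, level and genus the
  bundle of conformal blocks on $\mgnb$ becomes nef after a canonical
  modification along the boundary and a non-positive twist by the
  cotangent classes. This gives an explicit family of nef divisors on
  all $\mgnb$. The case of $\mg{sl}_2$ answers a question of Fakhruddin
  on symplectic conformal blocks and shows that the conformal block
  divisors of all the Virasoro minimal models of type $(2,2k+1)$ are
  nef.
\end{abstract}

\maketitle

\section{Introduction}

A simple Lie algebra $\mg{g}$, a level $\ell$ and weights
$\ovl=(\la_1,\dots,\la_n)$ determine a bundle of conformal blocks $\V$
on $\mgnb$ \cite{TUY}. Fakhruddin \cite{Fak} observed that $\V$ is
globally generated when $g=0$ and computed its Chern classes, so
obtaining a large supply of nef classes on $\mnb$. He also found that
this positivity breaks down for $g>0$. The degree on $\omc_{1,1}$ was
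negative in all his examples other than $\mg{e}_8$ at level $1$, and he
obtained nef divisors only after adding a multiple of the Hodge class
$\hod$. The aim of this article is to show that conformal blocks are
positive in every genus once they are extended over the boundary in a
different way.

Much has been learnt since \cite{Fak}. The Chern characters are known in
all genera \cite{MOPPZ}, also for vertex operator algebras \cite{DGT},
and global generation in genus $0$ has been studied in this wider setting
\cite{DG}, \cite{CL}. On the other hand, Alexeev has recently disproved
the F-conjecture \cite{Ale}. A divisor can therefore no longer be
presumed nef because it has non-negative degree on F-curves, and this was
the evidence available for some of the divisors in \cite{Fak} and
\cite{Choi}.

Along a boundary divisor $\V$ splits into summands indexed by the weights
$\mu$ of level $\ell$. We allow sections to have a pole of order
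$(\mu|\mu)/2\ell$ in the direction of the $\mu$'th summand. This gives a
vector bundle $\W$ on a root stack over $\mgnb$. Our main result, Theorem
\ref{thm:main}, is that the $\Q$-twisted bundle
\[
\wt{\V}=\W\Bigl\langle-\sum_{i=1}^n\frac{(\la_i|\la_i)}{2\ell}\,\psi_i\Bigr\rangle
\]
\emph{is nef for all $\mg{g}$, $\ell$, $\ovl$, $g$ and $n$}. In
particular all its Schur classes are nef. Its first Chern class is given
in Corollary \ref{cor:c1}. Even for $g=0$ this is in general not
proportional to $c_1(\V)$, and its nefness amounts to an \emph{upper}
bound for $c_1(\V)$. Theorem \ref{thm:zero} gives a necessary condition
for it to have degree zero on a curve. The proof rests on three facts:
\begin{itemize}
\item conformal blocks of different levels can be multiplied, and an
  inequality for the weights of affine Lie algebras shows that our
  modification respects the product;
\item the WZW connection is projectively unitary;
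\item after the modification, the exponents of the connection are bounded
  independently of the level.
\end{itemize}
The last two facts bound the slopes of $\wt{\V}$ on a fixed curve
uniformly in the level, and the first allows us to remove the bound by
taking powers.

For $\mg{g}=\mg{sl}_2$ and $g=0$, the class $\ell\,c_1(\wt{\V})$ is the
difference of the determinants for $\mg{sp}_{2\ell}$ at level $1$ and for
$\mg{sl}_2$ at level $\ell$. Fakhruddin showed that this difference is
F-nef and left open whether it is nef \cite[\S 5.2.3]{Fak}. Our theorem
shows that it is, and by a separate argument we prove that it is even
base point free (Theorem \ref{thm:bpf}). It is ample exactly when it is
positive on F-curves. It follows that the level $1$ determinants for
$G_2$ and $F_4$ with non-zero weights are ample, which in \cite{Fak} was
conditional on the F-conjecture. We also deduce that the divisors
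attached to the Virasoro algebras $\mr{Vir}_{2,2k+1}$ are nef for all
$k$, $g$ and $n$ (Corollary \ref{cor:vir}); these were studied by Choi
\cite{Choi}, who proved nefness in many cases. We do not determine the
nef cone of any $\mgnb$, and for general $\mg{g}$ we do not know whether
our divisors are semiample.

The product of conformal blocks and its degenerations at the boundary
were studied by Manon \cite{Man} and Belkale--Gibney \cite{BG}. Removing
an error term by taking powers is a familiar device from the work of
Viehweg on direct images. The exponent $(\mu|\mu)/2\ell$ is the one that
occurs in degenerations of classical theta functions, and $\wt{\V}$ may
be viewed as a non-abelian relative of the direct images of cubical line
bundles considered by Moret-Bailly \cite{MB}.

\smallskip

In \S\ref{sec:conf} we collect the known results that we use. The
modified bundles are constructed in \S\ref{sec:mod} and shown to be nef
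in \S\ref{sec:pos}. The case of $\mg{sl}_2$ is treated in
\S\ref{sec:sl2}, and \S\ref{sec:q} lists some open questions.

\subsection{Notation}
We work over $\C$. The invariant form $(\,|\,)$ on $\mg{g}$ is normalised
so that the highest root $\theta$ has $(\theta|\theta)=2$. We write
$h^\vee$ for the dual Coxeter number, $\rho$ for the half sum of the
positive roots and, for $\ell\geq1$, $P_\ell$ for the set of dominant
weights $\mu$ with $(\mu|\theta)\leq\ell$. The irreducible
$\mg{g}$-module of highest weight $\mu$ is $V_\mu$ and its dual is
$V_{\mu^*}$. The integrable $\hat{\mg{g}}$-module of level $\ell$ with
$V_\mu$ in degree $0$ is $\mc{H}_\mu=\bigoplus_{d\geq0}\mc{H}_\mu(d)$. We
put
\[
\mathsf{c}_\ell=\frac{\ell\dim\mg{g}}{\ell+h^\vee},\qquad
h_\ell(\mu)=\frac{(\mu|\mu+2\rho)}{2(\ell+h^\vee)},\qquad
q_\ell(\mu)=\frac{(\mu|\mu)}{2\ell},\qquad p_\ell=h_\ell-q_\ell ,
\]
and omit the subscript when the level is $\ell$. If $x=\mu/\ell$ then
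\begin{equation}\label{eq:p}
p_\ell(\mu)=\frac{(\mu|\rho)-h^\vee h_\ell(\mu)}{\ell}
=\frac{\ell}{\ell+h^\vee}\Bigl((x|\rho)-\frac{h^\vee}{2}(x|x)\Bigr).
\end{equation}
Since $x$ lies in the closed fundamental alcove, there is a constant $K$,
depending only on $\mg{g}$, such that
\begin{equation}\label{eq:K}
|p_\ell(\mu)|\leq K\qquad\text{for all $\ell$ and all $\mu\in P_\ell$.}
\end{equation}

We use $\Q$-twisted bundles $E\langle D\rangle$ as in \cite[\S
6.2]{Laz}. Such a bundle on a proper Deligne--Mumford stack is nef if for
every map $f$ from a smooth projective curve and every line subbundle
$M\subset f^*E^*$ we have $\deg M\leq\deg f^*D$. Extensions and tensor
products of nef bundles are nef.

\section{Conformal blocks}\label{sec:conf}

Nothing in this section is new. We follow the conventions of \cite[\S
2]{Fak}.

\subsection{Products}
Let $\V$ be the bundle of conformal blocks on $\mgnb$ for
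$\ovl\in P_\ell^n$ and let $r$ be its rank. The fibre of the dual bundle
$\V^*$ at $(C,x_1,\dots,x_n)$ consists of the linear forms on
$\mc{H}_{\ovl}=\bigotimes_i\mc{H}_{\la_i}$ which are invariant under
$\mg{g}\otimes\mc{O}(C\setminus\{x_i\})$. We call these forms
\emph{blocks}. Here one first adds points of weight $0$, if needed, so
that every component of $C$ is marked.

For $N\geq1$ let $\V_N$ be the bundle with level $N\ell$ and weights
$N\ovl$. There is a unique map of $\hat{\mg{g}}$-modules
$\mc{H}_{\la+\la'}\to\mc{H}_\la\otimes\mc{H}_{\la'}$ respecting highest
weight vectors, the level of the source being the sum of the other two
levels. Restriction along these maps defines a commutative and
associative product of blocks. It is compatible with changes of
coordinates and with adding points of weight $0$, so it gives maps
$\V_a^*\otimes\V_b^*\to\V_{a+b}^*$ on $\mgnb$ \cite{Man}.

\begin{lem}\label{lem:domain}
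  The product of two non-zero blocks on a pointed curve, connected or
  not, is non-zero.
\end{lem}

\begin{proof}
  Let $\mg{n}$ be the direct sum, over the marked points, of copies of
  the negative nilpotent subalgebra of $\hat{\mg{g}}$. Each
  $\mc{H}_{\ovl}$ is a quotient of $U(\mg{n})$, so blocks are elements of
  $U(\mg{n})^*$, and their product is the one dual to the coproduct of
  $U(\mg{n})$. By the Poincar\'e--Birkhoff--Witt theorem $U(\mg{n})^*$ is
  a ring of formal power series, hence a domain.
\end{proof}

\subsection{Sewing}\label{sec:sew}
Let $x\in\mgnb$ be a curve with set of nodes $E$ and let $S$ be a small
ball around $x$ in its stratum. Choose coordinates $z_e,z_e'$ along the
two branches of each node of the family over $S$. Smoothing the nodes by
$z_ez_e'=t_e$ gives an analytic chart $U=S\times\Delta^E$ of $\mgnb$,
with $\Delta$ a disc, in which the boundary is $\prod_et_e=0$. We call
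this a \emph{plumbing chart} centred at $x$, and we shall shrink it
freely.

For $\ovm\in P_\ell^E$ let $\V_{\ovm}$ be the bundle on $S$ attached to
the normalised curves, with the extra weights $\mu_e,\mu_e^*$ at the two
points above the node $e$. There is a perfect graded pairing between
$\mc{H}_\mu$ and $\mc{H}_{\mu^*}$, unique up to a scalar, such that
$(X(k)u,u')+(u,X(-k)u')=0$ for $X\in\mg{g}$ and $k\in\Z$. Let
$\gamma_{\mu,d}\in\mc{H}_\mu(d)\otimes\mc{H}_{\mu^*}(d)$ be the dual
tensor and $\gamma_\mu(t)=\sum_d\gamma_{\mu,d}t^d$. For a section $\xi$
of $\V_{\ovm}^*$ put
\[
\wt{\xi}(v)=\xi\Bigl(v\otimes\bigotimes_{e\in E}\gamma_{\mu_e}(t_e)\Bigr),
\qquad v\in\mc{H}_{\ovl}.
\]
For a function $\varphi$ on $P_\ell$ we write
$t^{\varphi(\ovm)}=\prod_et_e^{\varphi(\mu_e)}$. Choose a frame of each
$\V_{\ovm}^*$, and denote the union of these frames by
$\xi_1,\dots,\xi_r$, with $\xi_j$ a section of $\V^*_{\ovm_j}$. Recall
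that $\V$ has a canonical flat projective connection over $\mgn$. The
following is the sewing theorem of \cite[\S 6]{TUY}; see \cite{Gui} for a
detailed treatment of convergence and of several nodes.

\begin{prop}\label{prop:sew}\mbox{}
\begin{enumerate}
\item The series $\wt{\xi}_j$ converge and form a frame of $\V^*$ on $U$.
\item The restriction of $\wt{\xi}_j$ to $t_e=0$ corresponds under the
  factorisation isomorphism to the block obtained by sewing $\xi_j$ at
  the nodes other than $e$.
\item The multivalued frame $(t^{h(\ovm_j)}\wt{\xi}_j)_j$ is projectively
  parallel along each slice $\{s\}\times(\Delta\setminus0)^E$.
\end{enumerate}
\end{prop}

\subsection{Unitarity}

\begin{thm}\label{thm:unit}
  The projective connection on $\V|_{\mgn}$ preserves the conformal class
  of a positive definite Hermitian metric.
\end{thm}

For $g=0$ there is a geometric proof, due to Ramadas \cite{Ram} for
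$\mg{sl}_2$ and to Belkale \cite{Bel} for all $\mg{g}$. For arbitrary $g$
the theorem follows from the unitarity of the modular categories of
quantum groups, proved by Kirillov \cite{Kir} and Wenzl \cite{Wen},
together with Finkelberg's equivalence \cite{Fin} and the fact that a
modular functor is determined by its genus $0$ part \cite{BK},
\cite{AU}. We use it only for sufficiently large levels, so the small
levels excluded in \cite{Fin} play no role.

We write $f_1\ll f_2$ if $f_1/f_2$ is locally bounded on $U$, including
at the boundary, and $f_1\asymp f_2$ if also $f_2\ll f_1$.

\begin{lem}\label{lem:metric}
  On $U\cap\mgn$ the invariant conformal class on $\V^*$ contains a
  metric such that
  \[
  \Bigl\|\sum_ja_j\wt{\xi}_j\Bigr\|\asymp\sum_j|a_j|\,\bigl|t^{-h(\ovm_j)}\bigr| .
  \]
  The metrics so obtained from two plumbing charts are equivalent under
  $\asymp$ on the overlap.
\end{lem}

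\begin{proof}
  Scale the metric so that the Gram matrix of the frame in Proposition
  \ref{prop:sew}(3) has determinant $1$. This matrix is then constant
  along the slices and continuous in $s$, which gives the estimate. A
  generator of $\det\V^*$ has norm $\asymp\prod_e|t_e|^{-b_e}$, where
  $b_e=\sum_jh(\mu_{j,e})$. By Proposition \ref{prop:sew}(2), $b_e$
  depends only on the branch $t_e=0$ of the boundary and not on the
  chart. Two conformal metrics with equivalent determinants are
  equivalent.
\end{proof}

\subsection{The first Chern class}
Let $\delta_\Gamma$ run over the boundary divisors of the stack $\mgnb$
and let $\delta$ be their sum. Let $r_{\Gamma,\mu}$ be the rank of the
$\mu$'th summand in the factorisation of $\V$ along $\delta_\Gamma$, so
that $\sum_\mu r_{\Gamma,\mu}=r$. For a function $\varphi$ on $P_\ell$
with $\varphi(\mu)=\varphi(\mu^*)$ put
\[
D(\varphi)=r\sum_i\varphi(\la_i)\psi_i
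-\sum_\Gamma\sum_{\mu\in P_\ell}\varphi(\mu)\,r_{\Gamma,\mu}\,\delta_\Gamma .
\]
The computations of \cite{Fak}, in the form given in \cite{MOP},
\cite{MOPPZ}, say that
\begin{equation}\label{eq:c1}
c_1(\V)=\frac{r\,\mathsf{c}}{2}\,\hod+D(h).
\end{equation}

\section{The modified bundles}\label{sec:mod}

\subsection{An inequality for tensor products}
Let $\mu\in P_\ell$ and $\mu'\in P_{\ell'}$. The module
$\mc{H}_\mu\otimes\mc{H}_{\mu'}$ is a direct sum of graded submodules
$\mc{H}_\nu[k]$, where $\nu\in P_{\ell+\ell'}$ and $[k]$ indicates that
$V_\nu$ lies in degree $k\geq0$. Each occurs finitely often, and
$\mc{H}_{\mu+\mu'}[0]$ occurs exactly once.

\begin{lem}\label{lem:ineq}
  If $\mc{H}_\nu[k]$ occurs in $\mc{H}_\mu\otimes\mc{H}_{\mu'}$ then
  \[
  q_{\ell+\ell'}(\nu)\leq q_\ell(\mu)+q_{\ell'}(\mu')+k .
  \]
  Equality holds if and only if $\mu/\ell=\mu'/\ell'$, $\nu=\mu+\mu'$ and
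  $k=0$.
\end{lem}

\begin{proof}
  We can write $\nu=\beta+\beta'$ and $k=d+d'$, where $\beta$ is a weight
  of $\mc{H}_\mu(d)$ and $\beta'$ is a weight of $\mc{H}_{\mu'}(d')$. By
  \cite[Proposition 11.4]{Kac} we have
  $(\beta|\beta)-2\ell d\leq(\mu|\mu)$, with equality only if the affine
  weight given by $(\beta,d)$ is conjugate to the highest weight under
  the affine Weyl group. Thus $q_\ell(\beta)\leq q_\ell(\mu)+d$, and
  likewise for $\beta'$. By convexity
  \[
  q_{\ell+\ell'}(\beta+\beta')\leq q_\ell(\beta)+q_{\ell'}(\beta'),
  \]
  with equality only if $\beta/\ell=\beta'/\ell'$. This proves the
  inequality.

  If equality holds then $\beta/\ell=\beta'/\ell'=\nu/(\ell+\ell')$ lies
  in the closed alcove. The two affine weights are then dominant as well
  as conjugate to the highest weights, so they are the highest weights.
  The converse is clear.
\end{proof}

\subsection{Construction}
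For $m\geq1$ let $\pi:\mc{M}_m\to\mgnb$ be the smooth proper stack
obtained by extracting an $m$'th root of each local branch of the
boundary \cite{MO}. A plumbing chart $U$ gives a chart $U_m$ of
$\mc{M}_m$ with coordinates $t_e^{1/m}$. We always take $m$ so divisible
that $mq_{\ell'}$ is integer valued for the finitely many levels $\ell'$
under discussion. Everything below is compatible with replacing $m$ by a
multiple.

For a section $\xi$ of $\V_{\ovm}^*$ put
\[
\wh{\xi}=t^{q(\ovm)}\,\wt{\xi},
\]
and let $\W^*\subset\pi^*\V^*$ be the subsheaf on $U_m$ with frame
$\wh{\xi}_1,\dots,\wh{\xi}_r$. Its fibre at the centre $x$ is graded by
the labels $\ovm$. In the same way we define $\W_N^*\subset\pi^*\V_N^*$,
using $q_{N\ell}$. For the moment these sheaves depend on the chart.

\begin{lem}\label{lem:prod}
  The product maps $\W_a^*\otimes\W_b^*$ to $\W_{a+b}^*$. Let $w,w'$ be
  non-zero elements of the fibres of $\W_a^*,\W_b^*$ at $x$, with labels
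  $\ovm,\ovm'$. If $\ovm/a\neq\ovm'/b$ then $ww'=0$. If $\ovm/a=\ovm'/b$
  then $ww'$ is non-zero and has label $\ovm+\ovm'$.
\end{lem}

\begin{proof}
  Decompose $\mc{H}_\mu\otimes\mc{H}_{\mu'}$ into modules
  $\mc{H}_\nu[k]$, and give $\mc{H}_{\mu^*}\otimes\mc{H}_{\mu'^*}$ the
  dual decomposition into modules $\mc{H}_{\nu^*}[k]$. Then
  $\gamma_\mu(t)\otimes\gamma_{\mu'}(t)$ is the sum, over the summands,
  of the tensors $t^k\gamma_\nu(t)$.

  Now let $\xi,\xi'$ be blocks on the normalised curves, of levels
  $a\ell,b\ell$ and with labels $\ovm,\ovm'$. Choose a summand
  $\mc{H}_{\nu_e}[k_e]$ at each node. Restrict $\xi\otimes\xi'$ to these
  summands and their duals at the points above the nodes, and to
  $\mc{H}_{(a+b)\la_i}$ at the marked points. The result is a block
  $\eta$ of level $(a+b)\ell$ with label $\ov{\nu}$, since all the
  inclusions are maps of $\hat{\mg{g}}$-modules. Summing over all choices
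  we get an identity of power series
  $\wt{\xi}\,\wt{\xi}'=\sum\bigl(\prod_et_e^{k_e}\bigr)\wt{\eta}$, and
  therefore
  \[
  \wh{\xi}\,\wh{\xi}'=\sum\Bigl(\prod_e
  t_e^{\,k_e+q_{a\ell}(\mu_e)+q_{b\ell}(\mu'_e)-q_{(a+b)\ell}(\nu_e)}\Bigr)\,\wh{\eta}.
  \]
  By Lemma \ref{lem:ineq} all the exponents are non-negative, which is
  the first claim. A term survives at $t=0$ only if all its exponents are
  zero. There is no such term if $\ovm/a\neq\ovm'/b$. Otherwise there is
  exactly one, and for it $\eta$ is a non-zero multiple of the product
  $\xi\xi'$ on the normalised curve. We conclude by Lemma
  \ref{lem:domain}.
\end{proof}

\begin{prop}\label{prop:glue}
  The sheaves $\W^*$ on sufficiently small plumbing charts glue to a
  locally free subsheaf of $\pi^*\V^*$ on $\mc{M}_m$.
\end{prop}

\begin{proof}
  Fix a large integer $N>2Km$. Let $|\cdot|$ denote the metrics for which
  the chosen frames of $\W^*$ and $\W_N^*$ are orthonormal, and let
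  $|t|=\prod_e|t_e|$. If $w=\sum w_{\ovm}$ is a non-zero element of the
  fibre of $\W^*$ at $x$, then by Lemma \ref{lem:prod} we have
  $w^N=\sum w_{\ovm}^N\neq0$. By compactness of the unit sphere, after
  shrinking $U$ we have $|w^N|\asymp|w|^N$ uniformly for all vectors $w$.
  Lemma \ref{lem:metric} at level $N\ell$ and \eqref{eq:K} now give
  \[
  |t|^{K}|w|^N\ll\|w^N\|\ll|t|^{-K}|w|^N .
  \]
  The middle term is independent of the chart up to $\asymp$. So if
  $|\cdot|'$ comes from a second chart, then $|w|'\ll|t|^{-2K/N}|w|$ on
  the overlap. The entries of the matrix relating the two frames of
  $\W^*$ are meromorphic in the $t_e^{1/m}$, and $2K/N<1/m$, so they are
  holomorphic. The same holds for the inverse matrix. The sheaf obtained
  by gluing is algebraic by GAGA.
\end{proof}

Let $\W\supset\pi^*\V$ be the dual bundle and define
\[
\wt{\V}=\W\Bigl\langle-\sum_iq(\la_i)\psi_i\Bigr\rangle .
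\]
The inclusion $\det\pi^*\V\subset\det\W$ vanishes to order
$\sum_\mu q(\mu)r_{\Gamma,\mu}$ along $\delta_\Gamma$. Hence by
\eqref{eq:c1}
\begin{equation}\label{eq:c1mod}
c_1(\wt{\V})=c_1(\V)-D(q)=\frac{r\,\mathsf{c}}{2}\,\hod+D(p)
\end{equation}
in $\mr{Pic}(\mc{M}_m)_\Q=\mr{Pic}(\mgnb)_\Q$.

\subsection{Factorisation}
Let $\omc'\to\mgnb$ be one of the gluing maps onto a boundary divisor, so
that $\omc'$ is $\omc_{g-1,n+2}$ or a product of two moduli stacks. Let
$Z$ be the reduced stack underlying $\omc'\times_{\mgnb}\mc{M}_m$. Locally
$Z$ is a branch $t_e^{1/m}=0$ of a chart $U_m$, and it is a gerbe over
the root stack of $\omc'$. For $\mu\in P_\ell$ let $\V'_\mu$, $\W'_\mu$
and $\wt{\V}'_\mu$ be the pullbacks to $Z$ of the bundles on the latter
with weights $(\ovl,\mu,\mu^*)$. In the case of a product these are
external tensor products.

\begin{prop}\label{prop:fact}
  $\wt{\V}|_Z$ has a filtration whose associated graded is
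  $\bigoplus_\mu\wt{\V}'_\mu$.
\end{prop}

\begin{proof}
  We work with the dual. For $a\in\frac1m\Z$ consider the local sections
  $s$ of $\W^*$ which are divisible by $t_e^a$ as sections of
  $\pi^*\V^*$, and let $F^a$ be their image in $\W^*|_Z$. This definition
  is independent of the chart. In a chart, $F^a$ is the subbundle spanned
  by the $\wh{\xi}_j$ with $q(\mu_{j,e})\geq a$.

  Let $\mc{N}$ be the normal bundle of $Z$. The leading term
  $(t_e^{-a}s)|_Z$ is intrinsically a section of
  \[
  \pi^*\V^*|_Z\otimes\mc{N}^{-ma}=\bigoplus_\mu\V'^*_\mu\otimes\mc{N}^{-ma}.
  \]
  Project it to the summands with $q(\mu)=a$. By Proposition
  \ref{prop:sew}(2) the result depends only on the class of $s$ in
  $F^a/F^{a+1/m}$, and the $\wh{\xi}_j$ with $q(\mu_{j,e})=a$ go to the
  defining frames of the $\W'^*_\mu$. Thus
  \[
  F^a/F^{a+1/m}\cong\bigoplus_{q(\mu)=a}\W'^*_\mu\otimes\mc{N}^{-ma}.
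  \]
  The class of $\mc{N}^{-m}$ is $\psi'+\psi''$, the sum of the cotangent
  classes at the two glued points. So the class of $\mc{N}^{-ma}$ is
  $q(\mu)\psi'+q(\mu^*)\psi''$, which is the twist at these points in the
  definition of the dual of $\wt{\V}'_\mu$.
\end{proof}

\section{Positivity}\label{sec:pos}

\subsection{}
We need an elementary form of the semistability of unitary local systems.

\begin{lem}\label{lem:slope}
  Let $W$ be a vector bundle of rank $R$ on a smooth projective curve $B$
  and let $\Sigma\subset B$ be finite. Suppose that $W$ has a
  projectively flat Hermitian metric over $B\setminus\Sigma$. Suppose
  also that near each $b\in\Sigma$ there are a coordinate $z$ and a frame
  $(w_j)$ such that
  \[
  \Bigl\|\sum a_jw_j\Bigr\|\asymp\sum|a_j|\,|z|^{-\alpha_j},\qquad|\alpha_j|\leq A_b,
  \]
  for some metric in the given conformal class. Then every line subsheaf
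  $M\subset W$ satisfies
  \[
  \deg M\leq\frac{\deg W}{R}+2\sum_{b\in\Sigma}A_b .
  \]
\end{lem}

\begin{proof}
  We may assume that $M$ is a subbundle. The induced metric on
  $H=M^{\otimes R}\otimes(\det W)^{-1}$ depends only on the conformal
  class. Locally on $B\setminus\Sigma$ this class contains a flat metric,
  so $\log\|\sigma\|$ is subharmonic there for every local holomorphic
  section $\sigma$ of $H$. Near $b$ a generator $\sigma$ satisfies
  $\|\sigma\|\ll|z|^{-2RA_b}$, so $\log\|\sigma\|+2RA_b\log|z|$ is
  bounded above and extends subharmonically across $b$. For a non-zero
  rational section $\sigma$ we therefore have an inequality of currents
  \[
  \tfrac{\sqrt{-1}}{\pi}\,\partial\bar{\partial}\log\|\sigma\|
  \geq\mr{div}(\sigma)-2R\sum_bA_b[b].
  \]
  Integrating over $B$ gives $\deg H\leq2R\sum_bA_b$.
\end{proof}

\begin{thm}\label{thm:main}
  Let $\mg{g}$ be a simple Lie algebra, $\ell\geq1$, $\ovl\in P_\ell^n$
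  and $2g-2+n>0$. Then $\wt{\V}$ is nef.
\end{thm}

\begin{proof}
  We use induction on $3g-3+n$, for all weights at once. Let
  $f:B\to\mc{M}_m$ be a map from a smooth projective curve. If its image
  lies in the boundary, then after a finite cover of $B$ it factors
  through one of the stacks $Z$. In this case $f^*\wt{\V}$ is nef by
  Proposition \ref{prop:fact} and induction.

  Suppose then that $B$ meets $\mgn$, and let $M\subset f^*\W^*$ be a
  line subbundle. We have to show that
  \[
  \epsilon:=\deg M+\sum_iq(\la_i)\,\psi_i\cdot B\leq0 .
  \]
  Let $N$ be large. To pull back $\W_N$ we may have to enlarge $m$ and
  pass to a finite cover of $B$. This multiplies all the degrees below by
  the same number, so we suppress it from the notation. By Lemma
  \ref{lem:prod} the product gives a map $M^{\otimes N}\to f^*\W_N^*$. By
  Lemma \ref{lem:domain} it is non-zero at the points of $B$ lying over
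  $\mgn$.

  Let $b\in B$ map to the boundary. By Lemma \ref{lem:metric}, the
  pullback of the frame $(\wh{\xi}_j)$ of $\W_N^*$ satisfies the
  hypothesis of Lemma \ref{lem:slope} with
  \[
  \alpha_j=\sum_ep_{N\ell}(\mu_{j,e})\,\mr{ord}_b(t_e).
  \]
  By \eqref{eq:K} we may take $A_b=K\sum_e\mr{ord}_b(t_e)$, so that
  $\sum_bA_b=K\,\delta\cdot B$. If $r_N$ is the rank of $\V_N$, we obtain
  \[
  N\deg M\leq-\frac{c_1(\W_N)\cdot B}{r_N}+2K\,\delta\cdot B .
  \]
  Since $q_{N\ell}(N\la_i)=Nq_\ell(\la_i)$, this can be rewritten as
  \[
  N\epsilon\leq-\frac{c_1(\wt{\V}_N)\cdot B}{r_N}+2K\,\delta\cdot B .
  \]
  By \eqref{eq:c1mod} and \eqref{eq:K}, the class $c_1(\wt{\V}_N)/r_N$ is
  a linear combination of $\hod$, the $\psi_i$ and the $\delta_\Gamma$
  whose coefficients are at most $\max(K,\dim\mg{g})$ in absolute value.
  The right hand side is therefore bounded independently of $N$, and so
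  $\epsilon\leq0$.
\end{proof}

\begin{cor}\label{cor:c1}
  Every Schur polynomial in the Chern classes of $\wt{\V}$ is a nef class
  on $\mgnb$. In particular the divisor
  \[
  \frac{r\,\ell\dim\mg{g}}{2(\ell+h^\vee)}\,\hod+r\sum_ip(\la_i)\psi_i
  -\sum_\Gamma\sum_{\mu\in P_\ell}p(\mu)\,r_{\Gamma,\mu}\,\delta_\Gamma
  \]
  is nef, where
  \[
  p(\mu)=\frac{2\ell(\mu|\rho)-h^\vee(\mu|\mu)}{2\ell(\ell+h^\vee)} .
  \]
  Equivalently, for every complete curve $B$ in $\mgnb$,
  \begin{equation}\label{eq:upper}
  h^\vee\deg(\V|_B)\leq
  \Bigl(D\bigl((\,\cdot\,|\rho)\bigr)+\frac{r\,\ell\dim\mg{g}}{2}\,\hod\Bigr)\cdot B .
  \end{equation}
\end{cor}

\begin{proof}
  For the first statement apply the theorem of Fulton and Lazarsfeld
  \cite[\S 8.3]{Laz} on a projective variety finite and surjective over
  $\mc{M}_m$. The others follow from \eqref{eq:c1mod}, \eqref{eq:p} and
  \eqref{eq:c1}.
\end{proof}

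\begin{rems}\mbox{}
\begin{enumerate}
\item For simply laced $\mg{g}$ at level $1$ we have $p=0$, so
  $c_1(\wt{\V})$ is a multiple of $\hod$ and \eqref{eq:upper} is an
  equality in genus $0$. For $\mg{e}_8$ at level $1$ the only weight is
  $0$ and $\wt{\V}=\V$. This accounts for the exception found in
  \cite{Fak}.
\item No other multiple of $q$ would work. Indeed, take
  $\mg{g}=\mg{sl}_2$ and consider $c_1(\V)-sD(q)$. For $\ell=1$ and
  $\ovl=(1,1,1,1)$ its degree on $\omc_{0,4}$ is $1-s$. For $\ell=2$ and
  $\ovl=(2)$ its degree on $\omc_{1,1}$ is $(s-1)/12$.
\item For $g=0$ and large $\ell$ the bundle $\V$ is trivial, so
  $D((\,\cdot\,|\rho))$ is nef. Its coefficients then involve only
  ordinary tensor product multiplicities.
\end{enumerate}
\end{rems}

\subsection{Curves of degree zero}

\begin{thm}\label{thm:zero}
  Let $B\to\mgnb$ be a map from a smooth projective curve which meets
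  $\mgn$, and suppose that $c_1(\wt{\V})\cdot B=0$. Then at each point of
  $B$ mapping to the boundary, at most one labelling $\ovm$ of the nodes
  has $\V_{\ovm}\neq0$.
\end{thm}

\begin{proof}
  After a finite cover we may assume that $B$ lifts to $\mc{M}_m$ and
  carries a line bundle $T$ of degree $\sum_iq(\la_i)\psi_i\cdot B$. Put
  $W=\W^*|_B\otimes T$ and $W_2=\W_2^*|_B\otimes T^{\otimes2}$. Both have
  nef duals by Theorem \ref{thm:main}. As $W$ has degree $0$ it is
  semistable, hence so is $W\otimes W$.

  Let $I$ be the image of the product $W\otimes W\to W_2$. Then
  $\deg I\geq0$, while the saturation of $I$ in $W_2$ has degree at most
  $0$. So $I$ is a subbundle of $W_2$, and it is semistable of degree
  $0$.

  Semistable bundles of degree $0$ on $B$ form a Tannakian category, and
  each point of $B$ defines a fibre functor. On the subcategory generated
  by $W$ any two fibre functors over $\C$ are isomorphic \cite[Theorem
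  3.2]{DM}. Hence the bilinear maps $W_b\times W_b\to I_b$, for $b\in B$,
  are all isomorphic. For $b$ over $\mgn$ this map has no zero divisors,
  by Lemma \ref{lem:domain}. At a point with two different labellings it
  would have zero divisors, by Lemma \ref{lem:prod}.
\end{proof}

\section{The case $\mg{g}=\mg{sl}_2$}\label{sec:sl2}

In this section $\V$ is the bundle for $\mg{sl}_2$ at level $\ell$, and
$P_\ell=\{0,1,\dots,\ell\}$. We have
\[
h(i)=\frac{i(i+2)}{4(\ell+2)},\qquad \ell\,p(i)=\frac{i(\ell-i)}{2(\ell+2)} .
\]

\subsection{Comparison with $\mg{sp}_{2\ell}$}
Let $\V^{\mr{sp}}$ be the bundle for $\mg{sp}_{2\ell}$ at level $1$ with
weights $\varpi_{\la_1},\dots,\varpi_{\la_n}$, where $\varpi_0=0$. By
\cite[\S 5.2.3]{Fak} the bijection $i\mapsto\varpi_i$ preserves all ranks,
and the conformal weight of $\varpi_i$ is
\[
\frac{i(2\ell+2-i)}{4(\ell+2)}=h(i)+\ell\,p(i).
\]
The central charge is $\ell(2\ell+1)/(\ell+2)$. So \eqref{eq:c1} and
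\eqref{eq:c1mod} give
\begin{equation}\label{eq:sp}
c_1(\V^{\mr{sp}})-c_1(\V)=\ell\,c_1(\wt{\V})-\frac{\ell r}{2}\,\hod .
\end{equation}
On $\mnb$ the line bundle
\[
\mathbb{E}=\det\V^{\mr{sp}}\otimes(\det\V)^{-1}
\]
is therefore nef. The following stronger statement does not use Theorem
\ref{thm:unit}.

\begin{thm}\label{thm:bpf}
  For every $x\in\mnb$ there is a homomorphism $\V\to\V^{\mr{sp}}$ on
  $\mnb$ which is an isomorphism at $x$. In particular $\mathbb{E}$ is
  generated by its global sections.
\end{thm}

\begin{proof}
  Let $(X,\omega)$ be a symplectic plane and $Y$ a quadratic space with
  orthonormal basis $e_1,\dots,e_\ell$, so that
  $SL(X)\times O(Y)$ acts on the symplectic space $X\otimes Y$. The module
  $V_{\varpi_i}\subset\Lambda^i(X\otimes Y)$ contains the vectors
  $(v\otimes y_1)\wedge\dots\wedge(v\otimes y_i)$, which span a copy of
  $S^iX\otimes\Lambda^iY$. All its other $SL(X)$-constituents have
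  highest weight less than $i$.

  For $I\subset\{1,\dots,n\}$ put
  $\Lambda_I=\bigotimes_{i\in I}\Lambda^{\la_i}Y$, and write $\Lambda$
  when $I$ is the whole set. The embedding
  $\mg{sl}(X)\subset\mg{sp}_{2\ell}$ has Dynkin index $\ell$, so an
  element of $\Lambda^iY$ defines a map of $\wh{\mg{sl}}_2$-modules
  $\mc{H}_i\to\mc{H}_{\varpi_i}$. We get homomorphisms
  \[
  \phi_u:\V\to\V^{\mr{sp}},\qquad u\in\Lambda,
  \]
  depending linearly on $u$. Since $O(Y)$ lies in $Sp_{2\ell}$ and
  commutes with $SL(X)$, the map $\phi_u$ depends only on the projection
  of $u$ to $\Lambda^{O(Y)}$. Call $x$ \emph{good} if some $\phi_u$ is an
  isomorphism at $x$. This is an open condition. We show by induction on
  $n$ that all points are good. By \cite[Lemma 2.5]{Fak} we may regard
  blocks as invariant forms on the tensor product of the finite
  dimensional modules.

  \smallskip\emph{The case $n=3$.} We may assume $r=1$. There are then
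  disjoint subsets $A_{12},A_{13},A_{23}$ of $\{1,\dots,\ell\}$ such that
  $|A_{ij}|+|A_{ik}|=\la_i$ whenever $\{i,j,k\}=\{1,2,3\}$. Choose
  pairwise independent $v_1,v_2,v_3\in X$, and let
  $w_i\in V_{\varpi_{\la_i}}$ be the wedge product of the
  $v_i\otimes e_a$ for $a\in A_{ij}\cup A_{ik}$. Then
  $w_1\wedge w_2\wedge w_3$ generates the top exterior power of a
  symplectic subspace, so it pairs non-trivially with a power of the
  symplectic form. At level $1$ every invariant trilinear form is a block
  \cite[\S 5.2]{Fak}. Hence some $\phi_u$ is non-zero.

  \smallskip\emph{Boundary points.} Let $x$ be the union of two stable
  curves meeting at a node and carrying the marked points $I$ and $I^c$.
  For either Lie algebra, the space of blocks at $x$ is a direct sum over
  $\nu\in\{0,\dots,\ell\}$. The $\nu$'th summand is obtained by
  contracting blocks on the two sides with the invariant tensor in
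  $V_\nu^{\otimes2}$, respectively $V_{\varpi_\nu}^{\otimes2}$. Up to a
  non-zero scalar, the invariant tensor of $V_{\varpi_\nu}$ is the
  product of that of $S^\nu X$ and the invariant tensor $\kappa_\nu$ of
  $\Lambda^\nu Y$, plus terms involving only $S^\mu X$ with $\mu<\nu$.
  Thus $\phi_u$ is block triangular at $x$. Its $\nu$'th diagonal block
  is given by the maps $\phi$ of the two sides, applied to the image of
  $u\otimes\kappa_\nu$ in
  \[
  R_\nu=(\Lambda_I\otimes\Lambda^\nu Y)^{O(Y)}\otimes
  (\Lambda_{I^c}\otimes\Lambda^\nu Y)^{O(Y)} .
  \]
  By induction each $R_\nu$ contains an element giving an invertible
  diagonal block. The $O(Y)$-modules $\Lambda^\nu Y$ are irreducible,
  self-dual and pairwise non-isomorphic, so the map
  $\Lambda\to\bigoplus_\nu R_\nu$ is surjective by Schur's lemma. Hence
  $x$ is good.

  \smallskip\emph{Interior points.} For $n\geq4$ the boundary is not
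  empty, so by openness some point of $\mr{M}_{0,n}$ is good. Now
  $\mg{sl}(X)\oplus\mg{so}(Y)\subset\mg{sp}_{2\ell}$ is a conformal
  embedding. The level of $\mg{so}(Y)$ with respect to the form
  $\frac12\mr{tr}_Y$ is $4$, and the central charges satisfy
  \[
  \frac{3\ell}{\ell+2}+\frac{2\ell(\ell-1)}{\ell+2}=\frac{\ell(2\ell+1)}{\ell+2}.
  \]
  So the Sugawara operator $L_{-1}$ of $\mg{sp}_{2\ell}$ is the sum of
  those of the two factors. It follows, as in \cite{NT} and
  \cite{BelSD}, that the restriction of a parallel $\mg{sp}_{2\ell}$
  block to $\bigl(\bigotimes_iS^{\la_i}X\bigr)\otimes\Lambda$ is parallel
  for the tensor product of the KZ connections of $\mg{sl}(X)$ and
  $\mg{so}(Y)$. Parallel transport along a path of configurations in $\C$
  therefore carries $\phi_u$ at the initial point to $\phi_{Tu}$ at the
  final point, where $T\in GL(\Lambda)$ is the parallel transport for
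  $\mg{so}(Y)$. So all points of $\mr{M}_{0,n}$ are good.
\end{proof}

\begin{cor}\label{cor:ample}
  $\mathbb{E}$ is ample if and only if it has positive degree on all
  F-curves. In particular, the determinants of conformal blocks on $\mnb$
  for $G_2$ and $F_4$ at level $1$, with all weights non-zero, are ample.
\end{cor}

\begin{proof}
  If $\mathbb{E}$ is not ample then, being globally generated, it has
  degree $0$ on some irreducible curve $B$. Let $T$ be the dual tree at
  the generic point of $B$. For some vertex $v$ of $T$, the projection of
  $B$ to the corresponding factor $\omc_{0,n_v}$ is non-constant. Since
  $\mr{M}_{0,n_v}$ is affine, the image meets a boundary divisor
  $\delta_J$.

  Consider any labelling of the edges of $T$ for which all the vertices
  have non-zero rank. By factorisation and nefness, the line bundle
  $\mathbb{E}$ attached to $v$ has degree $0$ on $B$. By Theorem
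  \ref{thm:zero}, the bundle attached to $v$ has only one summand along
  $\delta_J$.

  Choose an F-curve $F$ in the closed stratum of $T$, varying in the
  factor $\omc_{0,n_v}$, one of whose three degenerations produces the
  node $J$. All the four-point bundles which occur in the factorisation
  of $\V|_F$ have one summand at this degeneration, so they have rank
  $1$. For $n=4$, subtracting the formulae of \cite[Propositions 5.4 and
  4.2]{Fak} gives $\deg\mathbb{E}=\binom{r}{2}$. Hence
  $\mathbb{E}\cdot F=0$. This proves the first statement.

  The level $1$ fusion rules of $G_2$ and $F_4$ are those of the weights
  $0,2$ of $\mg{sl}_2$ at level $3$. By \eqref{eq:c1} their determinants
  are positive multiples of $\mathbb{E}$ for $\ell=3$ and
  $\ovl=(2,\dots,2)$. They are positive on F-curves by \cite[\S
  5.2.8]{Fak}.
\end{proof}

\begin{rem}
  It was suggested in \cite[Remark 5.5]{Fak} that for $k\geq\ell$ the
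  determinants for $\mg{sp}_{2k}$ at level $\ell$ might dominate those
  for $\mg{sp}_{2\ell}$ at level $k$ with transposed diagrams. Theorem
  \ref{thm:bpf} proves this for $\ell=1$, but it fails whenever
  $k\geq\ell\geq2$. Take $n=4$ and all weights equal to $\varpi_k$. The
  summands at each boundary point have rank $1$ and labels $2\varpi_j$,
  $0\leq j\leq k$, and \eqref{eq:c1} gives degree $0$. Transposition
  preserves the fusion rules \cite{ORS}, so on the other side the weights
  are $k\varpi_1$ and the labels are $j\varpi_2$, $0\leq j\leq k$. Now
  \eqref{eq:c1} gives degree $k(k+1)/2$.
\end{rem}

\subsection{Virasoro minimal models}
Let $\ell$ be odd. The vertex operator algebra $\mr{Vir}_{2,\ell+2}$ has
central charge $1-3\ell^2/(\ell+2)$. Its simple modules can be indexed by
the even $i\in P_\ell$ in such a way that the fusion rules are those of
$\mg{sl}_2$ at level $\ell$ and the conformal weights are $-\ell\,p(i)$.
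For even weights $\ovl$ let $\V^{\mr{Vir}}$ be the associated bundle of
coinvariants on $\mgnb$. By \cite{DGT} its first Chern class is given by
\eqref{eq:c1}, using the ranks, central charge and conformal weights of
$\mr{Vir}_{2,\ell+2}$.

\begin{cor}\label{cor:vir}
  For all odd $\ell$ and all $g$, $n$ and $\ovl$, the divisor
  $-c_1(\V^{\mr{Vir}})$ is nef on $\mgnb$. For $g=0$ it is base point
  free.
\end{cor}

\begin{proof}
  The fusion ring of $\mg{sl}_2$ at odd level is the tensor product of
  its even part and the group ring of $\{0,\ell\}\cong\Z/2$, and
  $p(i)=p(\ell-i)$. So $r$ is $2^g$ times the rank of $\V^{\mr{Vir}}$,
  and comparing coefficients gives
  \begin{equation}\label{eq:vir}
  -2^gc_1(\V^{\mr{Vir}})=\ell\,c_1(\wt{\V})-\frac{r}{2}\,\hod .
  \end{equation}
  For $g=0$ this is $c_1(\mathbb{E})$, so Theorem \ref{thm:bpf} applies.

  For $g>0$ it suffices by \cite[Theorem 0.3]{GKM} to show that
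  \eqref{eq:vir} is nef on the locus of flag curves and non-negative on
  F-curves. The class $\hod$ vanishes on the flag locus and on all
  F-curves other than the family of elliptic tails, so there we may apply
  Corollary \ref{cor:c1}. By factorisation it remains to treat
  $\omc_{1,1}$ with an even weight $i$. Here $r=\ell+1-i$, and the labels
  at the node are the $r$ consecutive integers centred at $\ell/2$, each
  with rank $1$. Since $\hod$ and $\psi_1$ have degree $1/12$ and
  $\delta$ has degree $1$,
  \[
  \ell\deg\wt{\V}=\frac{r}{2(\ell+2)}
  \Bigl(\frac{3\ell^2+i(\ell-i)}{12}-\frac{\ell^2}{4}+\frac{r^2-1}{12}\Bigr)
  =\frac{r(r-1)}{24}.
  \]
  So \eqref{eq:vir} has degree $r(r-2)/24$, which is non-negative because
  $r$ is even.
\end{proof}

Combining this with \eqref{eq:sp} and the computation on $\omc_{1,1}$, we
see that for every $\ell$ and in every genus the class
\[
c_1(\V^{\mr{sp}})-c_1(\V)+\lfloor\ell/2\rfloor\,r\,\hod
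\]
is nef. Indeed, for even $\ell$ it equals $\ell\,c_1(\wt{\V})$. For odd
$\ell$ it is the right hand side of \eqref{eq:vir}, and the argument for
nefness just given applies to arbitrary weights. The coefficient
$\lfloor\ell/2\rfloor$ cannot be lowered, as one sees on $\omc_{1,1}$ by
taking $i=2\lfloor\ell/2\rfloor$.

\section{Questions}\label{sec:q}

\begin{ques}
  Is $c_1(\wt{\V})$ semiample on $\mnb$ for every $\mg{g}$?
\end{ques}

This holds for $\mg{sl}_2$ by Theorem \ref{thm:bpf}. The proof of Theorem
\ref{thm:main} produces no sections, and we know of no substitute for the
symplectic embedding in general.

\begin{ques}
  Are the divisors of Corollary \ref{cor:c1} nef in positive
  characteristic?
\end{ques}

Their definition makes sense over any field, but our argument depends on
unitarity.

\begin{ques}
  Is there an analogue of $\wt{\V}$ for other rational vertex operator
  algebras?
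\end{ques}

What we used is a sequence of unitary theories, with products, whose
conformal weights stay within a bounded distance of a homogeneous
function satisfying Lemma \ref{lem:ineq}.

\end{document}
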